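\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\CP}{\mathbb P}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Prime divisors of torsion orders]{Prime divisors of torsion orders of Fano hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the torsion order of a very general Fano hypersurface of degree $d\geq 26$ and dimension $N\leq 2^{d/4}$ is divisible by every positive integer smaller than $d$, in any characteristic. This removes the loss of $\log_2N$ from Schreieder's bound in an exponential range of dimensions. Unless $d$ is prime, it determines the prime divisors of the torsion order in that range.
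\end{abstract}

\maketitle

\section{Introduction}

The torsion order $\Tor(X)$ of a projective variety $X$ over a field $k$ is the least positive integer $e$ for which $e\Delta_X$ is rationally equivalent to the sum of a cycle $z\times X$ and a cycle that does not dominate the second factor; see \cite{CL}. For $X$ smooth and $k$ algebraically closed, it is the least positive integer that kills all classes of degree zero in $\CH_0(X_L)$, for all fields $L\supset k$. It equals $1$ for smooth stably rational varieties, and it divides the degree of every unirational parametrization.

Let $X\subset \CP^{N+1}_k$ be a smooth Fano hypersurface of degree $d$, so that $d\leq N+1$. An argument of Roitman (see \cite{CL}) gives
\begin{equation}\label{eq:upper}
\Tor(X)\mid d!\,.
\end{equation}
Hence only primes $p\leq d$ can divide $\Tor(X)$. We ask which of them do when $X$ is very general.

Totaro \cite{Tot} and Chatzistamatiou--Levine \cite{CL} obtained lower bounds when $d$ is at least about $2N/3$. Schreieder \cite{Sch19,Sch21} proved that for $d\geq4$, every integer
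\begin{equation}\label{eq:old}
m\leq d-\log_2N
\end{equation}
that is invertible in $k$ divides $\Tor(X)$. Lange--Schreieder \cite{LS} enlarged the range of dimensions for $m<d/2$. In characteristic different from two, Hotchkiss \cite{Hot} (for $d\geq 5$) and B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ} (for $d\geq 4$) recently treated $m=2$ in all dimensions. For a prime $p$ with $d/2<p<d$, these results stop at about $N=2^{d-p}$, and they give no case in which $p=d-1$. Our main result reaches all primes below $d$.

\begin{theorem}\label{thm:main}
Let $k$ be an uncountable field of any characteristic, and let $X\subset \CP^{N+1}_k$ be a very general Fano hypersurface of degree $d\geq \max\{26,\,4\log_2N\}$. Then $\Tor(X)$ is divisible by every positive integer $m<d$.
\end{theorem}

Together with (\ref{eq:upper}), this answers the above question in many cases.

\begin{corollary}
In Theorem \ref{thm:main}, assume that $d$ is not prime. Then a prime $p$ divides $\Tor(X)$ if and only if $p\leq d$.
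\end{corollary}

Theorem \ref{thm:main} follows from the next two results. In both, and in Corollary \ref{cor:asymptotic}, $X\subset\CP^{N+1}_k$ is a very general Fano hypersurface of degree $d\geq 4$ over an arbitrary uncountable field. The first concerns large primes and is the core of the paper.

\begin{theorem}\label{thm:primes}
Let $p$ be a prime with $d/2<p<d$, and put $\lambda=\lceil \log_2\frac{2p}{d-p+1}\rceil$. Then $p$ divides $\Tor(X)$ whenever
$$
N\leq (p-1)^{\lfloor (d-4)/(2\lambda)\rfloor}.
$$
\end{theorem}

The remaining integers require no bound on the dimension.

\begin{theorem}\label{thm:other}
An integer $m\geq 2$ divides $\Tor(X)$ in each of the following cases:
\begin{enumerate}[(a)]
\item $m\leq d/2$;
\item $d\geq 26$, $m\leq d$, and $m$ is not prime.
\end{enumerate}
\end{theorem}

For example, if $d=100$, then $\Tor(X)$ is divisible by all of $1,2,\dots,100$ for every $N$ with $99\leq N\leq 96^8\approx 7\cdot 10^{15}$. At the upper end of this range, (\ref{eq:old}) gives only $m\leq 47$. For large degrees we get the following.

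\begin{corollary}\label{cor:asymptotic}
For every $\eta>0$ there are $c>0$ and $d_0$ such that for $d\geq d_0$, the torsion order of $X$ is divisible by
\begin{enumerate}[(i)]
\item every $m<d$, if $N\leq 2^{d/(2+\eta)}$;
\item every $m\leq d-5\sqrt d$, if $N\leq 2^d$;
\item every $m\leq (1-\eta)d$, if $N\leq d^{cd}$.
\end{enumerate}
\end{corollary}

For large $d$, items (i) and (ii) contain all cases of (\ref{eq:old}).

The proofs use the degeneration method of Voisin \cite{Voi} and Colliot-Th\'el\`ene--Pirutka \cite{CTP}. As in \cite{LS}, we apply it to non-proper varieties. Our special fibres are built from diagonal forms $\sum z^{c_j}y_j^m$ with monomial coefficients, modelled on the Fermat--Pfister forms of \cite{Sch21}. To keep the degree low, we let coordinates of projective space approximate monomials in $z$ and take the errors as the variables $y_j$. This idea is used for quartics in \cite{BBPZ}, where the hypersurface degenerates along a Segre variety.

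When the errors are cut out by quadrics, their $m$-th powers have degree $2m$. The main new point is a way around this. We first impose a small number of quadratic relations. Their errors $u_i$ are not raised to the $m$-th power; they enter through the single product $u_1\cdots u_\ell(1-\sum u_i)$. About $\log_2m$ relations per variable give access to the powers of $z_i$ up to about $z_i^{\pm m/2}$. After that, a walk in the lattice of monomials adds exponentially many variables, each through a polynomial of degree only $m+1$. The obstruction is a symbol of units in Milnor K-theory, which we evaluate by valuations alone. For this reason $m$ need not be invertible in $k$.

The statement one would like to have is that every $m<d$ divides $\Tor(X)$ in every dimension. We do not prove this. For $d\geq 26$, what remains open are the primes between $d/2$ and $d$ in dimensions beyond Theorem \ref{thm:primes}. The value $m=d$ has to be excluded from such a statement, see Remark \ref{rem:d}.

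\section{Preliminaries}

\subsection{Conventions}
We fix $d\geq 4$, $N\geq d-1$ and the algebraic closure $k_0$ of a prime field. Let $\tau$ be the torsion order of the geometric generic hypersurface of degree $d$ in $\CP^{N+1}_{k_0}$. It is finite by (\ref{eq:upper}). Torsion orders do not change under extensions of algebraically closed fields \cite[Lemma 1.11]{CL}. Hence $\tau=\Tor(X_{\overline k})$ whenever $X$ has an equation whose coefficients are algebraically independent over the prime field. This applies to very general $X$. Since $\Tor(X_{\overline k})$ divides $\Tor(X)$, it suffices to prove all our results for $\tau$.

The standard basis of $\Z^n$ is $e_1,\dots,e_n$, and $z^a=z_1^{a_1}\cdots z_n^{a_n}$ for $a\in\Z^n$. For a subset $A\subset \Z^n$, we write $hA$ for the set of sums of $h$ elements of $A$. If $0\in A$, then $hA\subset (h+1)A$.

\subsection{Degenerations}\label{subsec:deg}
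Let $K$ be an algebraically closed field and $L\supset K$ an extension. Every finite extension of $K((t))$ has the form $K((\pi))$, and $K((\pi))\otimes_{K((t))}L((t))=L((\pi))$. The compositum of $L((t))$ and $\overline{K((t))}$ is therefore the union of these fields $L((\pi))$. A rational equivalence over the compositum is defined over one of them.

We call a $K$-scheme $V$ of finite type \emph{$\tau$-trivial} if $\tau[x]=0$ in $\CH_0(V_L)$ for every field $L\supset K$ and every $L$-point $x$ of the smooth locus of $V$. This property passes to open subschemes.

\begin{lemma}\label{lem:spec}
Let $\mathcal V$ be an affine $K[[\eps]]$-scheme of finite type with special fibre $V$ and $\tau$-trivial geometric generic fibre. If $\mathcal V$ is smooth over $K[[\eps]]$ at $x\in V(L)$, then $\tau[x]=0$ in $\CH_0(V_L)$.
\end{lemma}

\begin{proof}
By Hensel's lemma, $x$ lifts to an $L[[\eps]]$-point of the smooth locus. The class of its generic point is killed by $\tau$ over the compositum of $L((\eps))$ and $\overline{K((\eps))}$, hence over some $L((\pi))$. Now apply the specialization map \cite[\S 20.3]{Ful} over $L[[\pi]]$.
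\end{proof}

\begin{lemma}\label{lem:hyp}
Let $K\supset k_0$ be uncountable and algebraically closed, and let $G$ be a nonzero polynomial of degree at most $d$ on $\A^{N+1}_K$. Then $\{G=0\}$ is $\tau$-trivial.
\end{lemma}

\begin{proof}
Choose a polynomial $G'$ of degree $d$ whose coefficients are algebraically independent over the field generated by those of $G$. The family $\{G+\eps G'=0\}$ is smooth at every smooth point of $\{G=0\}$. Its geometric generic fibre is the affine part of a smooth hypersurface with torsion order $\tau$. This fibre is $\tau$-trivial, because $\tau$ kills the difference of any point and a point at infinity. So Lemma \ref{lem:spec} applies.
\end{proof}

\subsection{Milnor K-theory and higher local fields}
We use two standard facts about the residue maps and norms in Milnor K-theory, valid in every characteristic \cite[\S 7.4]{GS}.
\begin{itemize}
\item For a finite extension of complete discretely valued fields, the residue of the norm of a class is the norm of its residue.
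\item (Weil reciprocity.) For a regular proper integral curve $C$ over a field $F$ and $\alpha\in K^M_{q+1}(F(C))$, we have $\sum_{P\in C}N_{F(P)/F}\,\partial_P\alpha=0$.
\end{itemize}

A local field of dimension $0$ is the field $k_0$. A local field of dimension $q\geq 1$ is a complete discretely valued field over $k_0$ whose residue field is local of dimension $q-1$. Finite extensions of such a field $F$ are again local of dimension $q$. A choice of successive uniformizers gives a valuation $v\colon F^\ast\to \Z^q$, where $\Z^q$ is ordered lexicographically. The composition $\partial\colon K^M_q(F)\to \Z$ of the $q$ residue maps satisfies
$$
\partial(f_1,\dots,f_q)=\pm\det(v(f_1),\dots,v(f_q)).
$$
Since $k_0$ is algebraically closed, the first fact gives $\partial\circ N_{F'/F}=\partial$ for every finite extension $F'/F$.

Let $V$ be an affine $F$-scheme of finite type and $C\subset V$ an integral closed curve. Let $P$ be a closed point of the regular proper model of $F(C)$ that does not lie over $C$. The completion of $F(C)$ at $P$ is a local field of dimension $q+1$, and so we get a valuation
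$$
w\colon F(C)\longrightarrow \Gamma\cup\{\infty\},\qquad \Gamma=\Z^{q+1}.
$$
We call $w$ a \emph{boundary valuation} of $V$. Its first component is $w_1=\ord_P$, which vanishes on $F^\ast$.

\begin{lemma}\label{lem:pairing}
Let $f_1,\dots,f_q$ be units on $V$. Assume that $w(f_1)\wedge\dots\wedge w(f_q)\in \bigwedge^q\Gamma$ is divisible by $m$ for every boundary valuation $w$. Then $Q\mapsto \partial(f_1(Q),\dots,f_q(Q))$ defines a homomorphism $I\colon\CH_0(V)\to \Z/m$.
\end{lemma}

\begin{proof}
Let $C\subset V$ be an integral closed curve and $g\in F(C)^\ast$. Apply $\partial$ to Weil reciprocity for the symbol $(g,f_1,\dots,f_q)$ on the regular proper model of $C$. A point $P$ over $Q\in C$ contributes $\ord_P(g)\,[F(P):F(Q)]\,I(Q)$, and these terms add up to $I(\operatorname{div}g)$. Any other point contributes $\pm\det(w(g),w(f_1),\dots,w(f_q))$ for a boundary valuation $w$. This is divisible by $m$.
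\end{proof}

\section{Zero-cycles via symbols of units}\label{sec:models}

Let $m>1$ be a power of a prime $p$. Given $c_0,\dots,c_r\in \Z^n$ and a finite nonempty set $B\subset \Z^n$, we put
\begin{equation}\label{eq:H}
H=\sum_{j=0}^r z^{c_j}y_j^m+\sum_{b\in B}z^b .
\end{equation}
Let $D(H)$ be the set of all differences $c_i-c_j$ with $i\neq j$ and $c_j-b$ with $b\in B$.

\begin{definition}
We call $H$ \emph{admissible} if no element of $D(H)$ lies in $p\Z^n$ and $c_0$ is an interior point of the convex hull of $B$ in $\mathbb R^n$.
\end{definition}

For $\ell\geq 0$, let
$$
T=\Spec k_0[z_1^{\pm1},\dots,z_n^{\pm1},y_0,\dots,y_r,u_0^{\pm1},\dots,u_\ell^{\pm1}]/(u_0+\dots+u_\ell-1)
$$
and $\Pi=u_0u_1\cdots u_\ell$. Thus $\Pi=1$ if $\ell=0$. We will use the fields
$$
K=\overline{k_0((t))},\qquad L_0=k_0((s_1))\cdots((s_{n+\ell})),\qquad L=K\cdot L_0((t)).
$$
An $L_0((t))$-point of $T$ is \emph{standard} if $z_i=s_i$ and $u_j=s_{n+j}$ for all $i,j\geq 1$.

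In this section, $F$ denotes any field $L_0((\pi))$, where $k_0((\pi))$ is a finite extension of $k_0((t))$. It is local of dimension $1+n+\ell$. For a boundary valuation $w$ of a closed subscheme of $T_F$, the value $w(t)>0$ is a multiple of $w(\pi)$. We put
$$
\omega(w)=w(\pi)\wedge w(z_1)\wedge\dots\wedge w(z_n)\wedge w(u_1/u_0)\wedge\dots\wedge w(u_\ell/u_0).
$$
The last $\ell$ entries come from the usual coordinate symbol on the toric hypersurfaces $\{\Pi=\text{const}\}$, cf.\ \cite{DK}.

\begin{lemma}\label{lem:order}
Let $U\subset T_{k_0((t))}$ be a closed subscheme with a standard point $x$ such that $\tau[x]=0$ in $\CH_0(U_L)$. If an integer divides $\omega(w)$ for all $F$ and all boundary valuations $w$ of $U_F$, then it divides $\tau$.
\end{lemma}

\begin{proof}
By Section \ref{subsec:deg}, we have $\tau[x]=0$ over some $F$. Apply Lemma \ref{lem:pairing} to the units $\pi$, $z_i$ and $u_j/u_0$. At $x$, the function $u_0$ has valuation zero, and so $I(x)=\pm1$.
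\end{proof}

Consider $\Psi=\nu+t^EH$, where $E\geq 1$ and $\nu\in\{0,1\}$. If $\nu=1$, we assume $0\in B$. The \emph{terms} of $\Psi$ are the products $t^EM$, where $M$ is a monomial of $H$, together with $1$ if $\nu=1$. The minimum of $w$ on these terms is finite, because the $z^b$ are units. We say that $\Psi$ \emph{has a tie} if this minimum is attained at least twice.

\begin{lemma}\label{lem:tie}
Let $w$ be a boundary valuation of a closed subscheme $V\subset T_F$ with $\omega(w)\neq 0$.
\begin{enumerate}
\item If $\Psi$ has a tie, then $w(z^\delta)\in m\Gamma+\Z w(\pi)$ for some $\delta\in D(H)$.
\item If $H$ is admissible and $z^{c_0}y_0\Pi=\Psi$ holds on $V$, then $\Psi$ has a tie.
\end{enumerate}
\end{lemma}

\begin{proof}
The vectors $w(\pi),w(z_1),\dots,w(z_n)$ are linearly independent. So two terms that involve no $y_j$ cannot have the same value. Any other equality between the finite values of two terms gives the relation in (1).

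For (2), note that the $w(u_i)$ are pairwise distinct, since $\omega(w)\neq 0$. As $\sum u_i=1$, their minimum is $0$. Hence $w_1(u_i)\geq 0$ for all $i$, and $w_1(\Pi)\geq 0$. Suppose that $\Psi$ has no tie. Then $w(\Psi)$ is the minimum of the values of its terms. In particular $y_0\neq 0$ in $F(C)$, and since $w_1(t)=0$,
\begin{equation}\label{eq:ineq}
w_1(y_0)+w_1(\Pi)\leq w_1(M/z^{c_0})\quad\text{for every monomial $M$ of $H$.}
\end{equation}
Taking $M=z^{c_0}y_0^m$ gives $(m-1)w_1(y_0)\geq 0$. So the left hand side of (\ref{eq:ineq}) is non-negative, and $w_1(z^{b-c_0})\geq 0$ for all $b\in B$. Since $c_0$ is an interior point of the convex hull of $B$, this forces $w_1(z_i)=0$ for all $i$. Now (\ref{eq:ineq}) for $M=z^b$ shows that $w_1(y_0)=0$ and that $w_1(u_i)=0$ for all $i$. For $M=z^{c_j}y_j^m$, it shows $w_1(y_j)\geq 0$. Thus all regular functions on $T_F$ are regular at the point $P$ that defines $w$. So $P$ lies over the closed curve $C$, a contradiction.
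\end{proof}

\begin{proposition}\label{prop:one}
Let $H$ be admissible, and let $U\subset T_{k_0((t))}$ be given by
$$
z^{c_0}y_0\Pi=tH .
$$
There is a point $x\in U(L)$, at which the differential of this equation is nonzero, such that $\tau[x]=0$ in $\CH_0(U_L)$ implies $m\mid\tau$.
\end{proposition}

\begin{proof}
Give the $z_i$ and $u_j$ their standard values and put $y_1=\dots=y_r=0$. Modulo $t$, the resulting equation for $y_0$ has the simple root $0$. Hensel's lemma gives a standard point $x$ at which the derivative in $y_0$ is nonzero.

Let $w$ be a boundary valuation of $U_F$ with $\omega(w)\neq 0$. By Lemma \ref{lem:tie}, we have $w(z^\delta)\in m\Gamma+\Z w(\pi)$ for some $\delta\notin p\Z^n$. Such a $\delta$ is part of a basis of $\Z_{(p)}^n$. Computing $\omega(w)$ in this basis shows that it is divisible by the $p$-power $m$. We conclude by Lemma \ref{lem:order}.
\end{proof}

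For proper prime powers we will use a variant with two equations. Let $m'>1$ be another power of $p$, let $r\geq1$, and let $H'=\sum_{j=0}^r z^{c_j'}y_j^{m'}+\sum_{b\in B'}z^b$.

\begin{proposition}\label{prop:two}
Assume that $H$ is admissible with $0\in B$, that $c_1'$ is an interior point of the convex hull of $B'$, and that any $\delta\in D(H)$ and $\delta'\in D(H')$ are linearly independent modulo $p$. For $E$ sufficiently large, let $U\subset T_{k_0((t))}$ be given by
$$
z^{c_0}y_0\Pi=1+t^EH,\qquad z^{c_1'}y_1=tH' .
$$
There is a point $x\in U(L)$, at which the differentials of these equations are independent, such that $\tau[x]=0$ in $\CH_0(U_L)$ implies $mm'\mid\tau$.
\end{proposition}

\begin{proof}
As before, Hensel's lemma gives a standard point $x$ with $y_j=0$ for $j\geq 2$, at which the Jacobian matrix in $(y_0,y_1)$ is invertible.

Let $w$ be a boundary valuation of $U_F$ with $\omega(w)\neq0$. By Lemma \ref{lem:tie}, $1+t^EH$ has a tie. So some monomial $M$ of $H$ satisfies
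\begin{equation}\label{eq:large}
w(M)\leq -E\,w(t).
\end{equation}
We claim that $tH'$ has a tie as well. If not, then $y_1\neq 0$ and
$$
w(y_1)\leq w(t)+w(M'/z^{c_1'})\quad\text{for every monomial $M'$ of $H'$.}
$$
Taking $M'=z^{c'_1}y_1^{m'}$ gives $w(y_1)\geq -w(t)$. Hence $w(M'/z^{c_1'})\geq -2w(t)$ for all $M'$. The vectors $b-c_1'$ with $b\in B'$ span $\mathbb Q^n$ as a cone, and every $y_j$ occurs in $H'$. So each monomial of $H$ has a positive power that is a product of monomials $M'/z^{c_1'}$. It follows that $w(M)\geq -E_0\,w(t)$, where $E_0$ depends only on $H$ and $H'$. For $E>E_0$, this contradicts (\ref{eq:large}) and proves the claim.

By Lemma \ref{lem:tie}(1), there are $\delta\in D(H)$ and $\delta'\in D(H')$ with
$$
w(z^\delta)\in m\Gamma+\Z w(\pi),\qquad w(z^{\delta'})\in m'\Gamma+\Z w(\pi).
$$
The pair $\delta,\delta'$ is part of a basis of $\Z_{(p)}^n$. Hence $mm'$ divides $\omega(w)$, and Lemma \ref{lem:order} applies.
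\end{proof}

\section{Degeneration}

The equation in Proposition \ref{prop:one} may have very large degree. The following data realize it as a limit of equations of degree $d$. As before, $m>1$ is a prime power, and we now assume $m<d$.

\begin{definition}\label{def:chain}
A \emph{chain} in $\Z^n$ consists of vectors $\sigma_1,\dots,\sigma_\ell$, called \emph{seeds}, and pairs of vectors $(a_1,c_1),\dots,(a_r,c_r)$, called \emph{steps}, with the following properties. Put
$$
S_i=\{0,e_1,\dots,e_n,\sigma_1,\dots,\sigma_i\},\qquad A_j=S_\ell\cup\{a_1,\dots,a_j\}.
$$
Then $\sigma_i\in 2S_{i-1}-S_{i-1}$ for all $i$, and for all $j$,
\begin{equation}\label{eq:step}
c_j+ia_j\in (d-m+i)A_{j-1}\qquad\text{for }0\leq i\leq m .
\end{equation}
The \emph{length} of the chain is $n+\ell+r$. We call $c_j$ the \emph{coefficient} of the $j$-th step.
\end{definition}

\begin{theorem}\label{thm:chain}
Suppose given a chain of length $N$, an integer $h\geq1$, a vector $c_0\in hA_r$ and a set $B\subset dA_r$, such that the polynomial $H$ in (\ref{eq:H}) is admissible. Assume that $h+m\leq d$ and, if $\ell\geq 1$, that $h+2\ell+3\leq d$. Then $m$ divides $\tau$.
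\end{theorem}

\begin{proof}
Denote the coordinates of $\A^{N+1}$ by
$$
z_1,\dots,z_n,\quad \xi_1,\dots,\xi_\ell,\quad x_1,\dots,x_r,\quad y_0 .
$$
All degrees refer to these coordinates. We give $z_i$, $\xi_i$ and $x_j$ the weights $e_i$, $\sigma_i$ and $a_j$. Put $\rho_j=(m+1)^{r-j}$ for $0\leq j\leq r$.

We first construct a model of the ambient space. For each $i$, there are monomials $Q_i$ and $R_i$ in $z,\xi_1,\dots,\xi_{i-1}$, of degrees at most $2$ and $1$, such that $\xi_iR_i$ and $Q_i$ have the same weight. For $i,j\geq 1$ we put
$$
u_i=\eps^{-\rho_0}(\xi_iR_i-Q_i),\qquad y_j=\eps^{-\rho_j}(x_j-z^{a_j}),
$$
and $u_0=1-u_1-\dots-u_\ell$. This change of coordinates has the inverse
$$
\xi_i=(Q_i+\eps^{\rho_0}u_i)/R_i,\qquad x_j=z^{a_j}+\eps^{\rho_j}y_j .
$$
Let $\mathcal T$ be the open subscheme of $T\times_{k_0} \Spec K[[\eps]]$ obtained by successively inverting the functions $\xi_1,\dots,\xi_\ell$ defined by these formulas. By induction, $\xi_i\equiv z^{\sigma_i}$ modulo $\eps^{\rho_0}$. So $\mathcal T$ is affine and smooth over $K[[\eps]]$, its special fibre is $T_K$, and its generic fibre is open in $\A^{N+1}_{K((\eps))}$. On $\mathcal T$, a monomial of weight $a$ in $z,\xi,x_1,\dots,x_j$ is congruent to $z^a$ modulo $\eps^{\rho_j}$.

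Next we lift the terms of $H$. For $1\leq j\leq r$ and $0\leq i\leq m$, condition (\ref{eq:step}) gives a monomial $M_{j,i}$ in $z,\xi,x_1,\dots,x_{j-1}$ of weight $c_j+ia_j$ and degree at most $d-m+i$. The polynomial
$$
P_j=\sum_{i=0}^m(-1)^i\binom mi M_{j,i}\,x_j^{m-i}
$$
has degree at most $d$. On $\mathcal T$ we have
$$
P_j\equiv z^{c_j}(x_j-z^{a_j})^m=\eps^{m\rho_j}z^{c_j}y_j^m \pmod{\eps^{\rho_{j-1}}}.
$$
Since $\rho_{j-1}>m\rho_j$, the function $\eps^{-m\rho_j}P_j$ is regular on $\mathcal T$ and reduces to $z^{c_j}y_j^m$ modulo $\eps$.

Finally, choose a monomial $M$ in $z,\xi,x$ of weight $c_0$ and degree at most $h$. For $b\in B$, choose such a monomial $M_b$ of weight $b$ and degree at most $d$. Put
$$
G=My_0\Pi-t\Big(My_0^m+\sum_{j=1}^r\eps^{-m\rho_j}P_j+\sum_{b\in B}M_b\Big).
$$
Each $u_i$ is a polynomial of degree at most $2$, and $\Pi=1$ if $\ell=0$. Our assumptions therefore give $\deg G\leq d$. Moreover, $G$ is regular on $\mathcal T$ and reduces to $z^{c_0}y_0\Pi-tH$.

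So the special fibre of $\{G=0\}\subset\mathcal T$ is the scheme $U_K$ from Proposition \ref{prop:one}, and the family is smooth at the point $x$ found there. Its geometric generic fibre is $\tau$-trivial by Lemma \ref{lem:hyp}. Lemma \ref{lem:spec} gives $\tau[x]=0$ in $\CH_0(U_L)$, and hence $m\mid \tau$.
\end{proof}

\section{Proof of main results}

While constructing a chain, we write $A$ for the set $A_{j-1}$ obtained before the step under consideration.

\subsection{Large primes}

\begin{proof}[Proof of Theorem \ref{thm:primes}]
We apply Theorem \ref{thm:chain} with $m=p$. Note that $p$ is odd. Put
$$
n=\Big\lfloor \frac{d-4}{2\lambda}\Big\rfloor,\qquad g=\Big\lceil \frac{p}{d-p+1}\Big\rceil .
$$
Then $1\leq g\leq (p+1)/2$ and $\lambda=\lceil\log_2g\rceil+1$. Since $p\leq N\leq (p-1)^n$, we have $n\geq 2$.

\smallskip
\emph{The seeds.} For each basis vector $e\in\{e_1,\dots,e_n\}$, take the seeds $\lceil g/2^i\rceil e$ for $i=\lambda-2,\dots,0$, followed by $-ge$. These are allowed, because $\lceil g/2^{\lambda-1}\rceil=1$ and $2\lceil g/2^{i+1}\rceil-\lceil g/2^i\rceil\in\{0,1\}$. There are $\ell=n\lambda$ seeds in total.

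\smallskip
\emph{Filling the axes.} A pair $(a,c)$ satisfies (\ref{eq:step}) as soon as
\begin{equation}\label{eq:midpoint}
c\in A,\qquad 2a\in 2A,\qquad c+a\in 2A,
\end{equation}
since then $c+ia\in (i+1)A$ for all $i\geq0$. We use this to add all points of $[-g,g]$ on each coordinate axis, which we identify with $\Z$. There is nothing to do if $g=1$, so let $g\geq 2$. Then $2$ is a seed.

First let $a$ run in increasing order through the integers in $[3,g-1]$ that are not seeds, and take the step $(a,a-1)$. If $\sigma$ is the smallest seed above $a$, then $\sigma\leq 2a-2$. So $2a-\sigma$ and $2a-1-\sigma$ lie in $[0,a-1]\subset A$, which gives (\ref{eq:midpoint}).

Then take the step $(-1,g)$. It satisfies (\ref{eq:midpoint}), because $-2=-g+(g-2)$ and $g-1\in A$.

Finally, take the steps $(-a,1-a)$ for $a=2,\dots,g-1$. Here $-g\in A$, and both $g-2a$ and $g+1-2a$ lie in $[1-a,g]\subset A$. This gives (\ref{eq:midpoint}) again.

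The coefficients used on one axis are distinct elements of $[2-g,g]\setminus\{0,1\}$. The interval $[2-g,g]$ has $2g-1\leq p$ elements. So these coefficients, together with $0$ and $1$, are pairwise distinct modulo $p$. Since $(d-p+1)g\geq p$, from now on we have
\begin{equation}\label{eq:axes}
i\theta\in (d-p+1)A\qquad\text{for }\theta\in\{\pm e_1,\dots,\pm e_n\}\text{ and }0\leq i\leq p .
\end{equation}

\smallskip
\emph{The walk.} Consider the box
$$
W=\Z^n\cap\big([1,\tfrac{p-1}2]\times[1,p-1]\times[0,p-1]^{n-2}\big).
$$
Starting at the corner $\beta_1=e_1+e_2$, list its points as $\beta_1,\beta_2,\dots,\beta_{|W|}$ in such a way that consecutive points differ by a basis vector up to sign. Such a list exists by induction on the dimension of the box: traverse successive layers in alternating directions. Put $\beta_0=e_1$. For $j=1,\dots,|W|$, take the two steps
$$
(-\beta_j,\ \beta_{j-1})\quad\text{and}\quad(\beta_j,\ -\beta_j),
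$$
in this order. Before these steps, $\pm\beta_{j-1}\in A$. In each of the two steps the coefficient lies in $A$, which is (\ref{eq:step}) for $i=0$. Write $\beta_j=\beta_{j-1}+\theta$. For $1\leq i\leq p$,
\begin{align*}
\beta_{j-1}-i\beta_j&=(i-1)(-\beta_{j-1})-i\theta,\\
-\beta_j+i\beta_j&=(i-1)\beta_{j-1}+(i-1)\theta .
\end{align*}
By (\ref{eq:axes}), both vectors lie in $(d-p+i)A$. So (\ref{eq:step}) holds.

\smallskip
\emph{Conclusion.} Put $c_0=e_2$, $h=1$ and $B=\{\pm pg\,e_1,\dots,\pm pg\,e_n\}$. Then $B\subset dS_\ell$, and $c_0$ is an interior point of the convex hull of $B$. The points of $W\cup(-W)$ are pairwise distinct modulo $p$, and none of them lies on a coordinate axis modulo $p$. The walk uses as coefficients only $e_1$ and such points, each at most once. Filling the axes did not use the classes of $0$, $e_1$ or $e_2$. Hence $H$ is admissible.

The chain has length at least $2|W|=(p-1)^2p^{n-2}\geq N$. On the other hand, $n+\ell\leq 2n\lambda\leq d-4<N$. Omitting steps at the end, we get a chain of length $N$, and $H$ stays admissible. Finally, $h+p\leq d$ and $h+2\ell+3=2n\lambda+4\leq d$. Theorem \ref{thm:chain} gives $p\mid \tau$.
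\end{proof}

\subsection{The remaining integers}

\begin{proof}[Proof of Theorem \ref{thm:other}(a)]
We may assume that $m$ is a power of a prime $p$. We apply Theorem \ref{thm:chain} with $\ell=0$ and $h=2$. Since $d\geq 2m$, condition (\ref{eq:step}) holds for $(a,c)$ if $c+ia\in(m+i)A$ for $0\leq i\leq m$.

If $N\in\{3,4\}$, let $n=2$ and take the first $N-2$ of the steps $(0,e_1)$, $(0,e_2)$. With $c_0=e_1+e_2$ and $B=\{0,2me_1,2me_2\}$, the polynomial $H$ is admissible.

If $N\geq 5$, write $N=3n-4+\kappa$ with $n\geq 3$ and $0\leq\kappa\leq 2$. For $j=2,\dots,n-1$, take the two steps
$$
(e_{j-1}+e_j,\ \gamma_j)\quad\text{and}\quad(-e_j,\ e_{j-1}+me_j),
$$
where $\gamma_2=0$ and $\gamma_j=e_{j-2}-e_{j-1}$ for $j\geq 3$. In the first step, $\gamma_j\in 2A$, and for $1\leq i\leq m$ the vector $\gamma_j+i(e_{j-1}+e_j)$ is a sum of $2i\leq m+i$ basis vectors. In the second step, $e_{j-1}+(m-i)e_j\in mA$, because $e_{j-1}+e_j\in A$. Then take the first $\kappa$ of the steps $(0,e_2+e_n)$ and $(0,e_1+e_2+e_n)$, whose coefficients lie in $2A$. This chain has length $N$. Put
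$$
c_0=e_1+e_n,\qquad B=\{e_{n-1}\}\cup\{e_n+ma\mid a\in A_r\}\subset dA_r .
$$
Modulo $p$, the vectors $c_0,\dots,c_r,e_{n-1},e_n$ have pairwise distinct supports. So $D(H)$ does not meet $p\Z^n$. The points $e_n+ma$ with $a\in\{0,e_1,\pm e_2,\dots,\pm e_{n-1}\}$ span an affine hyperplane, and $c_0$ lies in the relative interior of their convex hull. The points $e_{n-1}$ and $(m+1)e_n$ of $B$ lie on opposite sides of this hyperplane. Hence $H$ is admissible, and $m\mid\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:other}(b)]
By (a), it suffices to show that $\tau$ is divisible by every prime power $p^a$ with $a\geq 2$ and $d/2<p^a\leq d$. Changing notation, we write $p^a=mm'$, where $m'=4$ if $p=2$ and $m'=p$ otherwise. As $d\geq 26$, we have $m>1$ and
\begin{equation}\label{eq:budget}
2m+2\leq d,\qquad 4m'+6\leq d .
\end{equation}
Indeed, $m\leq d/3$, and either $m'\leq 5$ or $4m'+6\leq p^2\leq d$.

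Write $N=4n+1+\kappa$ with $0\leq \kappa\leq 3$, and put $r=2n+1+\kappa$. Since $N\geq 25$, we have $n\geq 6$, and so $r+1\leq \binom{n+1}2$. We use Proposition \ref{prop:two} with the lattice $\Z^{2n}$ and $\ell=1$. Choose distinct vectors $c_0=e_1,c_1,\dots,c_r$ among the sums of one or two distinct elements of $\{e_1,\dots,e_n\}$. Choose $c_0',\dots,c_r'$ in the same way from $\{e_{n+1},\dots,e_{2n}\}$, with $c_1'=e_{n+1}$. Put
$$
B=\{0,\pm me_1,\dots,\pm me_{2n}\},\qquad B'=\{\pm m'e_1,\dots,\pm m'e_{2n}\}.
$$
Modulo $p$, the elements of $D(H)$ and $D(H')$ are nonzero, and they are supported on the first and the last $n$ coordinates, respectively. So the assumptions of Proposition \ref{prop:two} hold.

For $1\leq i\leq 2n$, put $x_i=(1+\eps y_{i+1})/z_i$. Let $\tilde H$ and $\tilde H'$ be obtained from $H$ and $H'$ by replacing $z_i^{-m}$ with $x_i^m$ and $z_i^{-m'}$ with $x_i^{m'}$. Consider the family in $T\times_{k_0}\Spec K[[\eps]]$ given by
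$$
z_1y_0u_0u_1=1+t^E\tilde H,\qquad z_{n+1}y_1-t\tilde H'=\eps u_1 .
$$
Its special fibre is the scheme $U_K$ from Proposition \ref{prop:two}, and it is smooth at the point $x$ found there.

On the generic fibre, use the $N+1$ coordinates $z_i$, $x_i$, $y_0$, $y_1$ and $y_j$ with $j\geq 2n+2$. Each remaining $y_{i+1}=\eps^{-1}(z_ix_i-1)$ is a quadric in them. Hence $\deg\tilde H\leq 2m+2$ and $\deg \tilde H'\leq 2m'+2$. The second equation expresses $u_1$ and $u_0=1-u_1$ as polynomials of degree at most $2m'+2$. By (\ref{eq:budget}), the first equation then exhibits the generic fibre as an open subset of a hypersurface of degree at most $d$ in $\A^{N+1}$. Lemmas \ref{lem:spec} and \ref{lem:hyp} give $\tau[x]=0$, and so $mm'\mid\tau$.
\end{proof}

\subsection{Numerical consequences}
By Theorem \ref{thm:other}, it remains to prove Theorem \ref{thm:main} and Corollary \ref{cor:asymptotic} when $m=p$ is a prime with $d/2<p<d$. Put $\mu=\log_2(p-1)$, and let $n\geq 2$ be minimal with $N\leq (p-1)^n$. Then
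\begin{equation}\label{eq:numerics}
\lambda\leq\lceil\log_2p\rceil\leq \mu+1,\qquad (n-1)\mu<\log_2N .
\end{equation}
By Theorem \ref{thm:primes}, it suffices to show $d\geq 2n\lambda+4$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Here $p\geq 17$, so $\mu\geq 4$, and $d>4(n-1)\mu$. If $n\geq 4$, then
$$
d-2n\lambda-4>(2n-4)\mu-2n-4\geq 6n-20>0 .
$$
If $n=3$, then $d>8\mu\geq 32$, and we need $d\geq 6\lambda+4$. This is clear for $\lambda\leq 4$. For $\lambda\geq 6$ it follows from $8\mu\geq 8\lambda-8$. If $\lambda=5$, then $p\neq17$ because $d\geq26$, and so $d>8\log_218>33$.

If $n=2$, we need $d\geq 4\lambda+4$. This is clear for $\lambda\leq 5$. For $\lambda\geq 6$ it follows from $d>2^{\lambda-1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:asymptotic}]
We have $\mu=\log_2d+O(1)$, and (\ref{eq:numerics}) gives $2n\lambda<2\lambda(1+\mu^{-1}\log_2N)$. In case (i), this is at most $(2+o(1))\,d/(2+\eta)$.

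In case (ii), $\lambda<\log_2(4\sqrt p/5)$, so $2\lambda\leq\mu-\frac12$ for large $d$. Hence $2n\lambda\leq d-d/(2\mu)+\mu$.

In case (iii), we may assume $\eta<1$. Then $\lambda<\log_2(4/\eta)$ and $n\leq (c+o(1))d$, and we take $c=1/(4\log_2(4/\eta))$.

In each case, $2n\lambda+4\leq d$ for large $d$.
\end{proof}

\begin{remark}\label{rem:d}
Let $k$ be algebraically closed, and let $N$ be so large that $X$ contains a linear space $\Lambda\simeq\CP^{d-1}$. A variant of Roitman's argument then gives $\Tor(X)\mid (d-1)!$. In particular, a prime degree $d$ does not divide $\Tor(X)$ in large dimension.

To see this, let $x\in X(k(X))$ be the generic point. Identify the complement of $\Lambda$ in the span of $\Lambda$ and $x$ with $\A^d_{k(X)}$, with $x$ as the origin. The equation of $X$ restricts to $f_1+\dots+f_{d-1}$, where $f_i$ is homogeneous of degree $i$. The common zero locus of the $f_i$ in $\Lambda_{k(X)}$ carries a zero-cycle of degree $(d-1)!$, and each of its points is joined to $x$ by a line in $X$. Hence $(d-1)!\,[x]$ comes from $\CH_0(\Lambda_{k(X)})$, which is generated by a $k$-point.
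\end{remark}

\end{document}
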